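\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsfonts,amsmath,amsthm,mathtools}

\newtheorem{define}{Definition}[section]
\newtheorem{lemma}[define]{Lemma}
\newtheorem{thm}[define]{Theorem}
\newtheorem{cor}[define]{Corollary}
\newtheorem{conj}[define]{Conjecture}

\usepackage{hyperref}
\hypersetup{linkcolor=blue,citecolor=blue,colorlinks=true}

\newcommand{\Dual}{\textbf{Dual}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{The complexity of hypergraph dualization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The blocker of a hypergraph is the family of its minimal transversals, and
dualization is the task of computing it. We give a deterministic dualization
algorithm with running time $N^{O(\sqrt{\log N/\log\log N})}$, where $N$ is the
combined size of the input and the output. This improves the bound
$N^{O(\log N/\log\log N)}$ proved by Fredman and Khachiyan in 1996. We also show
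that the new exponent is optimal up to a constant factor, unless the
Exponential Time Hypothesis fails. A much weaker hypothesis excludes
output-polynomial algorithms: any such algorithm would solve 3-SAT on $n$
variables in time $2^{O(n^{2/3}\log^{1/3}n)}$. The upper bound comes from an
online prediction rule which locates a missing transversal with $O(\log N)$
mistakes. The lower bound comes from a reduction from Set Cover based on
Reed--Solomon codes.
\end{abstract}

\section{Introduction}

Edmonds and Fulkerson~\cite{EF} studied the duality between a clutter $H$ and its
\emph{blocker} $b(H)$, the family of minimal sets meeting every edge of $H$. The
complements of these sets are the maximal independent sets of $H$, so many hard
problems become easy once $b(H)$ is known. Yolov~\cite{Yol16,Yol18} built a theory
of tree decompositions on this observation. His Intersecting Minor-Matching
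Theorem has two halves. If the rank of $H$ and the size of its matching minors are
bounded, then $b(H)$ has polynomial size, and it can be computed in polynomial
time. The same holds for the trace of $b(H)$ on a bag of bounded width. He asked
whether the bound on the rank is needed.

Behind the second half lies an older question: \emph{if the blocker is small, can
it be computed quickly?} For graphs the answer is yes~\cite{TIAS}, and it is
still yes for hypergraphs of any fixed rank~\cite{EG}. For unbounded rank, the
existence of an algorithm whose running time is polynomial in the size of the
input and the output has been asked about since the 1980s~\cite{LLR,JYP}. The
problem is known as \emph{hypergraph dualization}, \emph{monotone Boolean
dualization}, or \emph{minimal transversal enumeration}. It is equivalent to many
problems in databases, logic and learning~\cite{EG,BI,EMG}, and to the
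enumeration of minimal dominating sets in graphs~\cite{KLMN}.

Let $N$ denote the combined size of $H$ and $b(H)$. Fredman and
Khachiyan~\cite{FK} showed that $b(H)$ can be computed in time
$N^{O(\log N/\log\log N)}$. Their theorem makes coNP-hardness of the decision
version implausible, and it leaves two questions.

The first is \emph{whether the exponent can be lowered}. Later algorithms
improved on space, parallel time and the cost of
verification~\cite{Elb,BM,GM}, but to our knowledge the order of the exponent, as
a function of $N$, has not changed. We replace it by its square root, obtaining
the running time
\[
N^{O\left(\sqrt{\log N/\log\log N}\right)}.
\]
We also obtain the bound $N^{O(\log n)}$ for hypergraphs with $n$ vertices.

The second is \emph{whether the exponent can be made constant}. We reduce 3-SAT on
$n$ variables to dualization with $N=2^{O(n^{2/3}\log^{1/3}n)}$. An
output-polynomial algorithm would therefore solve 3-SAT within a bound of that
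form. The same reduction shows that, under the Exponential Time Hypothesis, the
exponent $\sqrt{\log N/\log\log N}$ is optimal up to a constant factor. In
particular, without a bound on the rank, the algorithmic half of a theorem like
Yolov's cannot be deduced from the size of the blocker alone. We do not settle his
conjectures about that size.

The algorithm rests on the following idea. We look for a missing transversal by
deciding the vertices one at a time, following the advice of a prediction rule
whenever this is possible. Each time the advice has to be ignored, an input set
certifies why. Certificates for mistakes of opposite kinds must intersect, and a
multiplicative weights rule can use this to keep the number of mistakes
logarithmic. It then remains to guess where the mistakes are.

In \S~2 we give the definitions, state the two main theorems, derive their
consequences and compare them with earlier work. The upper bound is proved in
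\S~3 and the reduction in \S~4. Some questions are collected in \S~5.

\section{Dualization and preliminaries}

\subsection{Notation}
We identify a hypergraph on a vertex set $V$ with its family of edges. Its
\emph{rank} is the size of a largest edge. We write $[k]=\{1,\dots,k\}$, $\log$
for the logarithm to base $2$, and $\ln$ for the natural logarithm. The field of
prime order $q$ is $\F_q$. Constants hidden in $O(\cdot)$ are absolute.

The \emph{Exponential Time Hypothesis} (ETH) of Impagliazzo and
Paturi~\cite{IP} asserts that for some $\delta>0$ no algorithm decides 3-SAT on
$n$ variables in time $2^{\delta n}$ for all large $n$.

\subsection{Blockers and proper colourings}

\begin{define}[Clutter and blocker]
A \emph{clutter} is a hypergraph whose edges are pairwise incomparable under
inclusion. A \emph{transversal} of $H$ is a set of vertices meeting all edges of
$H$. The \emph{blocker} $b(H)$ is the clutter of minimal transversals.
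\end{define}

Every clutter satisfies $b(b(H))=H$, see~\cite{EF}. Removing non-minimal edges
from a hypergraph does not change its transversals.

\begin{define}[The problem \Dual]
Given clutters $H$ and $G$ on $V$, decide whether $G=b(H)$. The size of the
instance is $N=|V|+|H|+|G|$.
\end{define}

It is convenient to treat the two clutters symmetrically.

\begin{define}[Proper colouring]
Two hypergraphs $F_0,F_1$ on $V$ form a \emph{crossing pair} if every edge of
$F_0$ meets every edge of $F_1$. A colouring $\chi:V\to\{0,1\}$ is \emph{proper}
if, for both $i\in\{0,1\}$, every edge of $F_i$ contains a vertex of colour $i$.
\end{define}

The next lemma is standard.

\begin{lemma}\label{lem:missing}
Suppose $G\subseteq b(H)$. The crossing pair $(F_0,F_1)=(H,G)$ has a proper
colouring if and only if $G\neq b(H)$. From a proper colouring, a member of
$b(H)\setminus G$ can be computed in polynomial time.
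\end{lemma}
\begin{proof}
A colouring is proper exactly when its colour class $0$ is a transversal of $H$
containing no edge of $G$. Every member of $b(H)\setminus G$ is such a set.
Conversely, any minimal transversal inside such a set lies in $b(H)\setminus G$,
and one can be found by removing vertices greedily.
\end{proof}

\subsection{The main theorems}

\begin{thm}[\textbf{Dualization Theorem}]\label{thm:upper}
Let $(F_0,F_1)$ be a crossing pair on $n\ge2$ vertices, and let
$N=n+|F_0|+|F_1|\ge4$. One can find a proper colouring, or conclude that there is
none, deterministically, in polynomial space and in time
\[
N^{O\left(\min\left\{\log n,\ \sqrt{\log N/\log\log N}\right\}\right)}.
\]
Moreover, if a proper colouring exists, then one can be found in polynomial time
with $O(\log^{3/2}N/\sqrt{\log\log N})$ nondeterministic bits.
\end{thm}

The proof is given in \S~3. The lower bound starts from the following form of
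Set Cover.

\begin{define}[Covering instance]
Let $q$ be a prime. A \emph{$(K,q)$-covering instance} consists of a nonempty set
$U\subseteq\F_q$ and sets $S_{j,a}\subseteq U$ for $j\in[K]$ and $a\in\F_q$. A
\emph{solution} is a tuple $(a_1,\dots,a_K)$ with
$S_{1,a_1}\cup\dots\cup S_{K,a_K}=U$.
\end{define}

\begin{thm}[\textbf{Reduction Theorem}]\label{thm:lower}
Given a $(K,q)$-covering instance and a positive integer $L$ with $K\le L^3$, one
can construct in time $q^{O(L^2)}$ clutters $H$ and $G\subseteq b(H)$ such that
\begin{enumerate}
\item $G$ has rank at most $2L$, and
\item $G\ne b(H)$ if and only if the covering instance has a solution.
\end{enumerate}
\end{thm}

The proof is given in \S~4.

\subsection{Consequences}

\subsubsection{Enumeration}

\begin{cor}\label{cor:enum}
\Dual{} can be decided in time $N^{O(\sqrt{\log N/\log\log N})}$. The blocker of a
hypergraph $H$ on $V$ can be listed so that the first $t$ members are produced
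within the same bound with $N=|V|+|H|+t$. The listing terminates within this
bound for $t=|b(H)|$.
\end{cor}
\begin{proof}
The inclusion $G\subseteq b(H)$ can be tested in polynomial time. If it holds,
apply Lemma~\ref{lem:missing} and Theorem~\ref{thm:upper}. To list $b(H)$, start
with $G=\emptyset$ and add missing minimal transversals until no proper colouring
remains.
\end{proof}

The same improvement applies to the joint generation scheme of~\cite{BI,GK}.

\begin{cor}
Suppose an upward closed family $\mathcal P$ of subsets of $V$ is given by a
membership oracle. The minimal members and the maximal non-members of $\mathcal P$
can be listed together in time $N^{O(\sqrt{\log N/\log\log N})}$, where $N$ is
$|V|$ plus the number of sets listed.
\end{cor}
\begin{proof}
Let $F_0$ consist of the minimal members found so far, and $F_1$ of the
complements of the maximal non-members found so far. This is a crossing pair. A
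colouring is proper exactly when its class $1$ contains no known minimal member
and lies in no known maximal non-member. Such a set exists if and only if one of
the lists is incomplete. Query it, and shrink or enlarge it greedily to obtain a
new entry.
\end{proof}

\subsubsection{Lower bounds}

\begin{cor}\label{cor:lower}
\leavevmode
\begin{enumerate}
\item Suppose \Dual{} has a polynomial-time algorithm. Then satisfiability of CNF
formulas with $n$ variables and $2\le m\le 2^n$ clauses can be decided in time
$2^{O(n^{2/3}\log^{1/3}m)}$. Also, given at most $M$ subsets of an $M$-element
set, one can decide in time $M^{O(K^{2/3})}$ whether it is covered by at most $K$
of them.
\item Under ETH there is $\delta>0$ such that no algorithm decides \Dual{} in time
$N^{\delta\sqrt{\log N/\log\log N}}$ for all large $N$.
\item Under ETH no algorithm decides \Dual{} in time $f(r)N^{o(r)}$, where $r$ is
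the smaller of the two ranks and $f$ is any function.
\end{enumerate}
The same statements hold for algorithms that compute the blocker, with $N$ the
combined size of input and output and $r$ the rank of the input.
\end{cor}
\begin{proof}
For Set Cover, choose a prime $M\le q\le 2M$. For each $j\in[K]$, list all the
given sets as the $S_{j,a}$, with repetitions if necessary. Now apply
Theorem~\ref{thm:lower} with $L=\lceil K^{1/3}\rceil$.

For a CNF formula, choose an integer $d$ with $\log m\le d\le n$ and a prime
$2^d\le q\le 2^{d+1}$. Identify the set $U$ of clauses with a subset of $\F_q$.
Split the variables into $K=\lceil n/d\rceil$ groups of size at most $d$. For
group $j$, let the sets $S_{j,a}$ list, for each assignment to the group, the
clauses which it satisfies. This covering instance has a solution if and only if
the formula is satisfiable. With $L=\lceil K^{1/3}\rceil$,
Theorem~\ref{thm:lower} produces an instance of \Dual{} whose size and
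construction time are
\[
2^{O(dL^2)}=2^{O(n^{2/3}d^{1/3})}.
\]
Taking $d=\lceil\log m\rceil$ proves the first statement.

A 3-CNF formula has at most $8n^3$ distinct nonempty clauses, so for it we get
$\log N=O(n^{2/3}\log^{1/3}n)$. Hence $\log^{3/2}N/\sqrt{\log\log N}=O(n)$. An
algorithm as in the second statement would decide 3-SAT in time
$2^{O(\delta n)+o(n)}$, which contradicts ETH when $\delta$ is small.

For the third statement fix $L$ and take $d=\lceil n/L^3\rceil$, which is at least
$\log(8n^3)$ for large $n$. Then $K\le L^3$ and $r\le 2L$, and the size and
construction time are $2^{O(n/L)}$ for large $n$. An exponent $o(r)$ would decide
3-SAT in time $2^{\varepsilon n}$ for large $n$, where $\varepsilon\to0$ as
$L\to\infty$.

Finally, an algorithm that computes blockers decides \Dual. Run it on $G$ for the
time it is allowed if $b(G)=H$, and accept exactly when it halts with output $H$.
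\end{proof}

\subsection{Comparison with earlier work}

Fredman and Khachiyan~\cite{FK} branch on a vertex and distinguish cases according
to its frequency in the two hypergraphs. Our treatment of rare vertices in
\S~\ref{sec:advice} is a version of their branching step for infrequent vertices.
The new ingredient is the prediction rule of \S~\ref{sec:predictor}. Its weight
updates are adapted from the Weighted Majority algorithm of Littlestone and
Warmuth~\cite{LW} and from Littlestone's Winnow algorithm~\cite{Lit}.

Eiter, Gottlob and Makino~\cite{EGM}, and Kavvadias and Stavropoulos~\cite{KS},
showed that non-duality can be certified with $O(\log^2N)$ nondeterministic bits.
The bound in~\cite{EGM} is in fact $O(\log^2N/\log\log N)$.
Theorem~\ref{thm:upper} improves this too.

For fixed rank $r$, Eiter and Gottlob~\cite{EG} decide \Dual{} in time $N^{O(r)}$,
so the third part of Corollary~\ref{cor:lower} is tight. The related problem of
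detecting large minimal transversals is studied by Schirneck~\cite{Sch}. A recent
preprint of Mary~\cite{Mar} gives lower bounds for that problem and for
enumeration in hypergraphs of bounded rank. We have not been able to consult its
full text. It may overlap with, or imply, parts of Corollary~\ref{cor:lower}, and
we claim no priority for any such part.

Lanzinger~\cite{Lan} mentions recent claims that ETH is false, which we have not
examined. Theorems~\ref{thm:upper} and~\ref{thm:lower} and the first part of
Corollary~\ref{cor:lower} are unconditional. ETH is used only for the exact order
of the exponents. To exclude output-polynomial dualization it is enough that one
of the two running times in that first part is unattainable.

\section{Proof of the Dualization Theorem}

If one of $F_0,F_1$ has no edges, it suffices to test the two constant colourings.
We therefore assume that both have edges. Fix an ordering $v_1,\dots,v_n$ of $V$.

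\subsection{Critical vertices}

\begin{define}[Critical vertex]
Let $\chi$ be a proper colouring. A vertex $v$ of colour $i$ is \emph{critical}
if some edge of $F_i$ has $v$ as its only vertex of colour $i$. We fix one such
edge, denote it by $f_v$, and call it the \emph{certificate} of $v$.
\end{define}

Thus $v$ is critical exactly when changing its colour makes $\chi$ improper. All
vertices of $f_v\setminus\{v\}$ have colour $1-\chi(v)$.

\begin{lemma}\label{lem:cross}
If $u$ and $v$ are critical vertices of different colours, then $u\in f_v$ or
$v\in f_u$.
\end{lemma}
\begin{proof}
One of $f_u,f_v$ lies in $F_0$ and the other in $F_1$, so they intersect. A common
vertex other than $u$ and $v$ would have both colours.
\end{proof}

\begin{define}[Predictor]
A \emph{predictor} is a rule which, given colours of $v_1,\dots,v_{j-1}$, names a
colour for $v_j$. When a predictor is run on a colouring $\chi$, a vertex is a
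\emph{mistake} if its colour under $\chi$ differs from the one named.
\end{define}

\begin{lemma}\label{lem:greedy}
If a proper colouring exists, then for every predictor there is a proper colouring
in which every mistake is critical.
\end{lemma}
\begin{proof}
Colour the vertices in order. Give $v_j$ the predicted colour if the resulting
partial colouring extends to a proper colouring, and the other colour otherwise.
The partial colouring always remains extendable, so the final colouring $\chi$ is
proper. Let $v_j$ be a mistake. Changing its colour in $\chi$ gives a colouring
that agrees with $\chi$ before $v_j$ and with the prediction at $v_j$. By
construction no such colouring is proper, so $v_j$ is critical.
\end{proof}

\subsection{A predictor with few mistakes}\label{sec:predictor}

Let $Q\ge16$ be an integer, and put
\[
k=\left\lceil\frac{\log N}{\log Q}\right\rceil,\qquad \theta=\frac1{2Q^2}.
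\]
The predictor works in three consecutive phases, numbered $0$, $1$ and $2$. Each
phase starts at the first vertex not yet processed, and the whole process stops
when the vertices run out. A phase keeps weights on the edges of one hypergraph.
We write $W$ for their current total, and $W(v)$ for the total weight of the edges
containing $v$.

\medskip\noindent
\textbf{Phase $i$, for $i\in\{0,1\}$.}
Give each edge of $F_i$ weight $1$, and set $X_i=\emptyset$. While $W>Q^{-k}$,
process the next vertex $v$ as follows. Let $p=W(v)/W$. Predict $1-i$ if
$p\ge1-1/Q$, and predict $i$ otherwise. Then read the colour of $v$.
\begin{enumerate}
\item If $v$ has colour $i$, set the weights of the edges containing $v$ to $0$.
\item If $v$ has colour $1-i$ and is a mistake, add $v$ to $X_i$, and divide by
$Q$ the weights of the edges \emph{not} containing $v$.
\item If $v$ has colour $1-i$ and is not a mistake, do nothing.
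\end{enumerate}
We call $v$ \emph{balanced} if $1/Q<p<1-1/Q$, and \emph{extreme} otherwise. These
two terms apply only to vertices processed in phases $0$ and $1$.

\medskip\noindent
\textbf{Phase $2$.}
Give each edge of $F_1$ weight $1$. For each remaining vertex $v$, predict $0$ if
$W(v)>\theta W$, and predict $1$ otherwise. If $v$ is a mistake of colour $0$,
double the weights of the edges containing $v$. If $v$ is a mistake of colour $1$,
set them to $0$.

\medskip
For the values of $Q$ used below, the predictor runs in time polynomial in $N$.
For the rest of the analysis we suppose that a proper colouring exists, and run
the predictor on the colouring $\chi$ given by Lemma~\ref{lem:greedy}. Every
$x\in X_i$ is then critical and has colour $1-i$. So $f_x\in F_{1-i}$, and all
vertices of $f_x\setminus\{x\}$ have colour $i$.

\begin{lemma}\label{lem:phase}
Each of the phases $0$ and $1$ has at most $4k$ extreme mistakes. Its extreme
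mistakes and its balanced vertices together number at most $kQ^2$. In particular,
$|X_i|\le kQ^2$.
\end{lemma}
\begin{proof}
During phase $i$ the total $W$ never increases. It starts at $|F_i|\le Q^k$ and
exceeds $Q^{-k}$ before the last step. So all steps except the last, taken
together, multiply $W$ by more than $Q^{-2k}$.

A mistake with $p\ge1-1/Q$ has colour $i$ and multiplies $W$ by $1-p\le1/Q$. A
mistake with $p\le1/Q$ has colour $1-i$ and multiplies $W$ by
$p+(1-p)/Q\le2/Q$. Both factors are at most $Q^{-1/2}$. If there are $e$ extreme
mistakes, then $(e-1)/2<2k$, and so $e\le4k$.

For a balanced vertex the prediction is $i$. If it is correct, $W$ is multiplied
by $1-p$. If it is wrong, $W$ is multiplied by $1-(1-p)(1-1/Q)$. Both factors are
at most $1-1/(2Q)\le\exp(-1/(2Q))$. Hence there are at most $4kQ\ln Q+1$ balanced
vertices. Finally, $4k+4kQ\ln Q+1\le kQ^2$ because $Q\ge16$.
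\end{proof}

The purpose of the first two phases is the following property.

\begin{lemma}\label{lem:dense}
Let $v$ be a mistake of colour $i$ in phase $2$. Then $X_i\neq\emptyset$, and
$v\in f_x$ for at least $|X_i|/Q^2$ of the vertices $x\in X_i$.
\end{lemma}
\begin{proof}
The only vertex of colour $i$ in the certificate $f_v\in F_i$ is $v$, which is
processed after phase $i$. So the weight of $f_v$ is never set to $0$ in phase
$i$, and at the end of that phase it equals $Q^{-|X_i\setminus f_v|}$. As phase
$2$ was reached, phase $i$ ended with $W\le Q^{-k}$. Therefore
\[
|X_i\setminus f_v|\ge k\ge |X_i|/Q^2,
\]
and in particular $X_i$ is nonempty. Each $x\in X_i\setminus f_v$ is critical of
colour $1-i$, so $v\in f_x$ by Lemma~\ref{lem:cross}.
\end{proof}

\begin{lemma}\label{lem:winnow}
Phase $2$ has at most $6Q^2\ln N$ mistakes.
\end{lemma}
\begin{proof}
Let there be $a$ mistakes of colour $0$ and $c$ of colour $1$. A mistake of the
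first kind multiplies $W$ by at most $1+\theta$, and one of the second kind by at
most $1-\theta$.

Suppose $a\ge1$. By Lemma~\ref{lem:dense} and averaging, there is $x\in X_0$ such
that $f_x$ contains at least $a/Q^2=2\theta a$ of the mistakes of colour $0$. The
only vertex of colour $1$ in $f_x$ is $x$, which belongs to phase $0$. So the
weight of $f_x$ is never set to $0$ in phase $2$. Comparing its final weight with
the total gives
\[
2^{2\theta a}\le N\exp(\theta a-\theta c).
\]
Since $2\ln2-1>1/3$, it follows that $a+c\le3\ln N/\theta=6Q^2\ln N$.

Suppose $a=0$ and $c\ge1$. Just before the last mistake $W$ is a positive integer.
Hence $1\le N\exp(-\theta(c-1))$, and $c\le2Q^2\ln N+1\le 6Q^2\ln N$.
\end{proof}

The mistakes of phase $2$ need not be listed individually, because a few edges
reveal all of them.

\begin{lemma}\label{lem:cover}
Let $t=\lceil Q^2\ln(6Q^2\ln N)\rceil+1$. For each $i\in\{0,1\}$ there is a family
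$\mathcal C_i$ of at most $t$ edges of $F_{1-i}$ such that
\begin{enumerate}
\item every vertex of phase $2$ lying in an edge of $\mathcal C_i$ has colour $i$,
and
\item every mistake of colour $i$ in phase $2$ lies in an edge of $\mathcal C_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
If there is no such mistake, take $\mathcal C_i=\emptyset$. Otherwise choose $t$
vertices of $X_i$ uniformly and independently, and take their certificates. The
first property holds because no vertex of $X_i$ belongs to phase $2$. By
Lemmas~\ref{lem:dense} and~\ref{lem:winnow}, the expected number of uncovered
mistakes of colour $i$ is at most $6Q^2\ln N\cdot\exp(-t/Q^2)<1$.
\end{proof}

\subsection{Describing the mistakes}\label{sec:advice}

There are at most $8k$ extreme mistakes, but naming one of them may take
$\log n$ bits. The next lemma shows how to name most of them more cheaply.

\begin{lemma}\label{lem:advice}
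Let $1\le s\le N$ be an integer. A polynomial-time algorithm, given
$F_0,F_1,Q,s$ and a suitable advice string of length
\[
O\left(kQ^2+t\log N+\Big(\frac{\log N}{s}+1\Big)\log N+k(s+\log\log N)\right),
\]
outputs a proper colouring.
\end{lemma}
\begin{proof}
We first describe some bookkeeping that accompanies the run of the predictor on
$\chi$ and does not affect the predictions. For $i\in\{0,1\}$ we keep a set
$A_i\subseteq\chi^{-1}(i)$, initially empty. Let $R_i$ be the family of edges of
$F_i$ disjoint from $A_i$.

Consider an extreme vertex $v$ whose \emph{predicted} colour is $i$. Call $v$
\emph{rare} if it lies in at most $2^{-s}|R_i|$ edges of the current family $R_i$,
and \emph{common} otherwise. Update $A_i$ as follows.
\begin{itemize}
\item If $v$ is common and is not a mistake, add $v$ to $A_i$. This multiplies
$|R_i|$ by at most $1-2^{-s}$.
\item If $v$ is a rare mistake, add $f_v\setminus\{v\}$ to $A_i$. Here $v$ has
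colour $1-i$, so the added vertices have colour $i$, and $f_v\in F_{1-i}$. Every
edge of $F_i$ meets $f_v$, so every edge remaining in $R_i$ contains $v$. This
multiplies $|R_i|$ by at most $2^{-s}$.
\end{itemize}
In all other cases the sets are unchanged.

If some $R_i$ becomes empty, we stop the run. In that case give colour $i$ to
$A_i$ and colour $1-i$ to all other vertices. This colouring is proper: $A_i$
meets all edges of $F_i$, and its complement contains $\chi^{-1}(1-i)$, which
meets all edges of $F_{1-i}$.

Before each step we have $1\le|R_i|\le N$ for both $i$. Hence the run has at most
$2(\log N/s+1)$ rare mistakes, and at most $2(2^s\ln N+1)$ common vertices that
are not mistakes. By Lemma~\ref{lem:phase} it has at most $8k$ common mistakes. So
the total number of common vertices is $2^{O(s+\log\log N)}$.

The advice consists of four lists, describing the run up to the point where it
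stops:
\begin{enumerate}
\item the colours of the balanced vertices, in order;
\item the families $\mathcal C_0$ and $\mathcal C_1$ of Lemma~\ref{lem:cover};
\item the pair $(v,f_v)$ for each rare mistake $v$;
\item the position of each common mistake in the sequence of common vertices.
\end{enumerate}
A vertex or an edge is specified by its index, using $O(\log N)$ bits. The four
lists account for the four terms in the statement.

The algorithm simulates the predictor and the bookkeeping. Suppose it has
recovered $\chi$ on the vertices before $v$, together with the sets $A_0,A_1$. It
can then compute the current phase and the prediction for $v$. In phases $0$ and
$1$ it can also tell whether $v$ is balanced, rare or common, and list 1, 3 or 4
respectively determines $\chi(v)$. List 3 supplies the certificate whenever the
bookkeeping needs one. In phase $2$, the algorithm gives $v$ colour $i$ if $v$
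lies in an edge of $\mathcal C_i$, and the predicted colour if $v$ lies in no edge
of $\mathcal C_0\cup\mathcal C_1$. This agrees with $\chi$ by
Lemma~\ref{lem:cover}. By induction the algorithm either recovers $\chi$, or stops
early with the proper colouring described above.
\end{proof}

\begin{proof}[Proof of the Dualization Theorem, Theorem~\ref{thm:upper}]
Put $\ell=\log N$, and choose
\[
Q=\max\{16,\lceil\ell^{1/5}\rceil\},\qquad
s=\left\lceil\sqrt{\ell\log\ell}\,\right\rceil.
\]
Then $k=O(\ell/\log\ell)$ and $t=O(\ell^{2/5}\log\ell)$. The first two terms in
Lemma~\ref{lem:advice} are $O(\ell^{7/5}\log\ell)$, and the last two are
$O(\ell^{3/2}/\sqrt{\log\ell})$. This proves the bound on nondeterministic bits.

To obtain a deterministic algorithm, try all advice strings of at most this
length, discard the malformed ones, and test whether the output is proper. If no
test succeeds, there is no proper colouring. This takes polynomial space and time
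$N^{O(\sqrt{\ell/\log\ell})}$.

For the other bound take $Q=16$. By Lemmas~\ref{lem:phase} and~\ref{lem:winnow},
the predictor makes $O(\log N)$ mistakes on $\chi$ in total. A colouring is
determined by its set of mistakes. So it suffices to try
$n^{O(\log N)}=N^{O(\log n)}$ sets, again in polynomial space. We use whichever
method has the smaller exponent.
\end{proof}

\section{Reducing Set Cover to dualization}

We build a hypergraph whose vertices are divided into blocks, so that solutions of
the covering instance give transversals with one vertex in each block. The
difficulty is to keep the number of other minimal transversals small. We arrange
that any two vertices of one block already meet all edges, except those belonging
to a few elements of $U$.

By adding indices $j$ for which all $S_{j,a}$ are empty, we may assume $K=L^3$.
Write the indices as pairs $(i,h)$ with $i\in[L^2]$ and $0\le h<L$. Let
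\[
V=\{(i,P): i\in[L^2],\ P\in\F_q[x],\ \deg P<L\},
\]
where the zero polynomial is included. The vertices with first coordinate $i$ form
\emph{block} $i$. If $P=\sum_{h<L}a_hx^h$, we say that $(i,P)$ \emph{covers} the
elements of $\bigcup_{h<L}S_{(i,h),a_h}$. Thus a solution is the same thing as a
choice of one vertex from each block such that every element of $U$ is covered.

For $u\in U$ and $y\in\F_q^{L^2}$, define
\[
e_{u,y}=\{(i,P)\in V:\ (i,P)\text{ covers }u,\text{ or }P(u)\ne y_i\}.
\]
Let $H$ be the clutter of minimal sets among the $e_{u,y}$.

\begin{define}
A set $D\subseteq V$ \emph{settles} $u\in U$ if some vertex of $D$ covers $u$, or
if $D$ contains two vertices $(i,P)$ and $(i,P')$ of one block with
$P(u)\ne P'(u)$.
\end{define}

\begin{lemma}\label{lem:settle}
A set $D$ is a transversal of $H$ if and only if it settles every $u\in U$.
\end{lemma}
\begin{proof}
A vertex covering $u$ lies in $e_{u,y}$ for every $y$. If $P(u)\ne P'(u)$, then
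for every $y$ one of these two values differs from $y_i$, so $(i,P)$ or $(i,P')$
lies in $e_{u,y}$. Hence a set that settles $u$ meets every $e_{u,y}$.

Suppose $D$ does not settle $u$. Then the vertices of $D$ in block $i$ have a
common value $y_i$ at $u$; if there are none, choose $y_i$ arbitrarily. No vertex
of $D$ covers $u$, so $D$ is disjoint from $e_{u,y}$.
\end{proof}

\begin{lemma}\label{lem:small}
A minimal transversal of $H$ with two vertices in one block has at most $2L$
vertices.
\end{lemma}
\begin{proof}
Let $D$ be such a transversal, containing $(i,P)$ and $(i,P')$ with $P\neq P'$.
The polynomial $P-P'$ has at most $L-1$ roots, so these two vertices settle all
but at most $L-1$ elements of $U$. By Lemma~\ref{lem:settle}, each remaining
element is settled by at most two vertices of $D$. We obtain a transversal inside
$D$ with at most $2+2(L-1)$ vertices, and by minimality it equals $D$.
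\end{proof}

\begin{proof}[Proof of the Reduction Theorem, Theorem~\ref{thm:lower}]
Let $G$ consist of the minimal transversals of $H$ that have two vertices in some
block. Then $G\subseteq b(H)$, and $G$ has rank at most $2L$ by
Lemma~\ref{lem:small}. There are $L^2q^L$ vertices and at most $q^{L^2+1}$ sets
$e_{u,y}$. We find $G$ by testing all nonempty sets of at most $2L$ vertices, of
which there are at most $(L^2q^L)^{2L}=q^{O(L^2)}$. So $H$ and $G$ can be
constructed in time $q^{O(L^2)}$.

We have $G\ne b(H)$ exactly when $H$ has a minimal transversal with at most one
vertex in each block. Equivalently, $H$ has a transversal with exactly one vertex
in each block. By Lemma~\ref{lem:settle}, a set of this form is a transversal if
and only if its vertices cover $U$. So $G\ne b(H)$ if and only if the covering
instance has a solution.
\end{proof}

\section{Open problems and further work}

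Yolov~\cite{Yol18} conjectured that excluding a matching minor forces the blocker
to have polynomial size, whatever the rank. By Corollary~\ref{cor:lower}, a
polynomial algorithm for such clutters should not be expected to follow from the
size bound alone. This suggests a separate algorithmic conjecture.

\begin{conj}
For every fixed $k$, the blocker of a clutter $H$ on $V$ with no matching minor of
size $k$ can be computed in time polynomial in $|V|+|H|+|b(H)|$.
\end{conj}

Our reduction turns an output-polynomial dualization algorithm into an
$M^{O(K^{2/3})}$-time algorithm for Set Cover, which falls short of
fixed-parameter tractability. We do not know whether output-polynomial dualization
can be excluded assuming only $\mathrm{FPT}\ne\mathrm{W}[1]$.

Finally, an optimisation problem may be easier than listing the whole blocker. Can
a transversal of minimum weight be found in time polynomial in
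$|V|+|H|+|b(H)|$ and the encoding length of the weights?

\end{document}
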